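\documentclass{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{Non-additivity of Rokhlin entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Rokhlin entropy is not additive under direct products. Every nonabelian free group of finite rank has a free weakly mixing action of infinite Rokhlin entropy whose Cartesian square has entropy zero. The product formula for outer Pinsker factors and the index formula for subgroups also fail. The lower bounds come from a sofic version of the concavified free entropy of Biane and Dabrowski.
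\end{abstract}

\maketitle

\section{Introduction}

Seward has developed an entropy theory for measure preserving actions of arbitrary countable groups, based on Rokhlin entropy. For an ergodic action $X$ this is the infimum $h(X)$ of the Shannon entropies of its generating partitions. It agrees with Kolmogorov--Sinai entropy for free actions of amenable groups, and the theorems of Krieger and Sinai hold for it \cite{S1,S4}. One of the first properties of classical entropy has however been missing, namely the formula
\begin{equation}\label{add}
h(X\times X')=h(X)+h(X').
\end{equation}
The inequality $\leq$ is immediate. The question whether equality holds goes back to the beginnings of the theory, see \cite{S2,S3} and the survey \cite{B4}.

Several neighbouring facts are known. Austin \cite{Au} showed that sofic entropy, which is a lower bound for $h$, is not additive. Since a given sofic approximation may have no models for a product, this yields no upper bound for Rokhlin entropy. He also recovered additivity for Cartesian powers after modifying the definition. Hayes \cite{Ha} proved a product formula for outer sofic Pinsker factors, under an assumption on the models. Bowen \cite{B3} showed that every ergodic action of a nonamenable group has an extension of entropy zero, but these extensions are not given as direct products. Airey, Bowen and Lin \cite{ABL} found a subshift with two different positive topological sofic entropies.

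In this paper we show that (\ref{add}) is false, even for $X'=X$. For every nonabelian free group of finite rank we construct a free weakly mixing action such that
$$h(X)=\infty,\qquad h(X\times X)=0.$$
Thus $X$ has no generating partition of finite entropy, while two independent copies of $X$ are generated by a single set. There is also an example with $0<h(X)<\infty$. In both cases the entropy already vanishes when $X$ is multiplied by an odometer.

The lower bound uses the idea of Biane and Dabrowski \cite{BD}. They replace Voiculescu's microstates by random microstates, and constrain only the barycenter. This gives a concave entropy, which agrees with the original one at extreme points, because a measure with barycenter near an extreme point is concentrated. We apply this to labellings of finite sets on which the group acts. It lets us mix labellings of different kinds, and average over all ways of gluing them, without controlling individual models or knowing that the intermediate limits are ergodic. Measures on sofic model spaces were used before by Bowen \cite{B2} and Austin \cite{Au}. In particular the sofic form of the extreme point argument appears in \cite{B2}, and we claim no novelty for sections 4 and 5. What is new is the construction of an action in which each of two independent copies supplies a way of decoding the other.

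Sections 2 and 3 fix the notation and give two criteria for vanishing of entropy. The concavified entropy is defined in section 4 and identified at extreme points in section 5. In section 6 we construct a one-sided linear recursion with many periodic solutions. Section 7 contains the construction of $X$ and the main result, Theorem \ref{main}. In section 8 we consider odometers and subgroups of finite index.

\section{The set of invariant measures}

All groups are countable and act on the right. Probability spaces are standard, and null sets are ignored. We write $\Z_2$ for the dyadic integers.

Let $K$ be a totally disconnected compact metrizable space. A group $G$ acts on $K^G$ by $(\omega g)(f)=\omega(gf)$. The set $\cS$ of invariant probability measures is convex, compact and metrizable in the weak$^*$ topology. Its extreme points are the ergodic measures.

If $V$ is a finite $G$-set, a \emph{labelling} is a map $\lambda:V\to K$. It defines points $\lambda_v\in K^G$ by $\lambda_v(g)=\lambda(vg)$, and a measure
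$$\tau_\lambda=\frac1{|V|}\sum_{v\in V}\delta_{\lambda_v}\in\cS .$$
A random labelling gives a random element of $\cS$, with barycenter $\Ex\tau_\lambda$.

An \emph{approximation} of $G$ is a sequence $\Sigma=(V_n)$ of finite $G$-sets such that each $g\neq1$ fixes $o(|V_n|)$ points. This is a particular kind of sofic approximation.

\section{Rokhlin entropy and negligible functions}

We denote Shannon entropy by $\Ent$. For a measure preserving action of $G$ on $X$, let $h(X)$ be the infimum of $\Ent(\alpha)$ over countable partitions $\alpha$ whose translates generate the $\sigma$-algebra. We will apply this only to ergodic actions.

Call a finite-valued function \emph{negligible} if, for every $\epsilon>0$, it is measurable with respect to the invariant $\sigma$-algebra generated by some partition of entropy less than $\epsilon$. Shannon entropy is countably subadditive, so the sets with negligible indicator form an invariant $\sigma$-algebra $\Pi(X)$. This is the outer Pinsker algebra. For the same reason, and by separability, all of $\Pi(X)$ is contained in the invariant $\sigma$-algebra generated by one partition of arbitrarily small entropy. Hence
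\begin{equation}\label{pinsker}
h(X)\leq\Ent(\alpha)\quad\text{if the translates of $\alpha$, together with $\Pi(X)$, generate.}
\end{equation}
In particular $h(X)=0$ if and only if $\Pi(X)$ is the whole $\sigma$-algebra.

\begin{lemma}\label{negl}
Let $\xi$ be a finite-valued measurable function on $X$.
\begin{enumerate}
\item[(i)] Assume that $g\in G$ acts aperiodically, and that $\xi(\omega g)$ is determined by $\xi(\omega)$ and the value at $\omega$ of a negligible function. Then $\xi$ is negligible.
\item[(ii)] Let $\Phi\subset G$ be finite, let $J\in\Pi(X)$ be invariant under $\Phi$, and let $t:J\to\Z_2$ be $\Pi(X)$-measurable. Assume that, for some integer $R$,
$$t(\omega g)-t(\omega)\in\{1,\ldots,R\}\qquad(\omega\in J,\ g\in\Phi),$$
and that $\xi(\omega)$ is determined by $(\xi(\omega g))_{g\in\Phi}$. Then the restriction of $\xi$ to $J$ is $\Pi(X)$-measurable.
\end{enumerate}
\end{lemma}

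\begin{proof}
Given a set $B$, consider the partition which records membership in $B$ and the value of $\xi$ on $B$. Its entropy tends to zero with the measure of $B$. It is therefore enough to recover $\xi$ from its translates and from $\Pi(X)$, for sets $B$ of arbitrarily small measure.

For (i), take a small set $B$ meeting almost every $\langle g\rangle$-orbit. By recurrence $\omega g^{-n}\in B$ for some $n\geq0$, and we compute $\xi$ forwards from there.

For (ii), let $M>R$ be a power of $2$. After adding a constant to $t$, the set $B=\{\omega\in J: t(\omega)\bmod M\in[0,R)\}$ has measure at most $R/M$. If $\omega\in J\setminus B$ and $g\in\Phi$, then either $\omega g\in B$, or the residue of $t(\omega g)$ in $[0,M)$ is larger than that of $t(\omega)$. We recover $\xi$ on $J$ by downward induction on the residue.
\end{proof}

Part (ii) is a form of the decoding wave of spatially coupled codes \cite{KRU}.

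\section{Sofic entropy and its modification}

Fix an approximation $\Sigma=(V_n)$ and a continuous map $\xi$ from $K$ to a finite set $A$. For $\mu\in\cS$ put
$$\underline h_\Sigma(\mu,\xi)=\inf_{\cO}\liminf_{n\to\infty}\frac1{|V_n|}\log\#\{\xi\circ\lambda:\ \lambda\in K^{V_n},\ \tau_\lambda\in\cO\},$$
where $\cO$ runs over the neighbourhoods of $\mu$. Replacing $\liminf$ by $\limsup$ and taking the supremum over $\xi$ gives the sofic entropy of Bowen \cite{B1} and Kerr--Li \cite{KL}, in the form given in \cite{Au}. Following \cite{BD}, we relax the constraint.

\begin{definition}
The \emph{concavified entropy} is
$$\tilde h_\Sigma(\mu,\xi)=\inf_{\cO}\liminf_{n\to\infty}\frac1{|V_n|}\sup\{\Ent(\xi\circ\lambda):\ \Ex\tau_\lambda\in\cO\},$$
where the supremum is over random labellings of $V_n$, and is $-\infty$ if there are none.
\end{definition}

This is an upper semi-continuous function of $\mu$. It is concave, as one sees by mixing the laws of two random labellings.

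\begin{proposition}\label{bound}
We have $\underline h_\Sigma(\mu,\xi)\leq\tilde h_\Sigma(\mu,\xi)\leq h(K^G,\mu)$.
\end{proposition}

\begin{proof}
For the first inequality take $\cO$ convex, select one labelling for each possible value of $\xi\circ\lambda$, and choose uniformly among them.

For the second, let $\alpha$ be a generating partition of finite entropy and let $0<\epsilon<1/2$. Outside a set of measure less than $\epsilon$, the function $\xi(\omega(1))$ is determined by finitely many translates of a finite coarsening of $\alpha$. Approximate this coarsening by a clopen partition. We obtain a continuous finite-valued function $\beta$ on $K^G$, a finite set $T\subset G$ and a map $f$ such that
$$\Ent_\mu(\beta)<\Ent(\alpha)+\epsilon,\qquad \mu\big\{\xi(\omega(1))\neq f((\beta(\omega g))_{g\in T})\big\}<\epsilon .$$
These two conditions define a neighbourhood $\cO$ of $\mu$.

Suppose $\Ex\tau_\lambda\in\cO$. By subadditivity and concavity, the family $(\beta(\lambda_v))_{v\in V_n}$ has entropy at most $|V_n|(\Ent(\alpha)+\epsilon)$. It predicts $\xi(\lambda(v))$ with an error probability whose average over $v$ is less than $\epsilon$. Fano's inequality and concavity give
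$$\frac{\Ent(\xi\circ\lambda)}{|V_n|}\leq\Ent(\alpha)+\epsilon+\Ent(\epsilon,1-\epsilon)+\epsilon\log|A|.$$
Let $\epsilon\to0$.
\end{proof}

\section{Extremal measures}

The next two statements are the analogues of Lemma 6.1 and Proposition 6.2 of \cite{BD}.

\begin{lemma}\label{conc}
Let $\mu\in\cS$ be ergodic, $\cO$ an open neighbourhood of $\mu$, and $\delta>0$. There is a neighbourhood $\cO'$ of $\mu$ such that every probability measure on $\cS$ with barycenter in $\cO'$ gives mass at least $1-\delta$ to $\cO$.
\end{lemma}

\begin{proof}
Otherwise compactness yields a probability measure with barycenter $\mu$ which gives mass at least $\delta$ to the closed set $\cS\setminus\cO$. But the only measure representing an extreme point is the Dirac mass.
\end{proof}

\begin{proposition}\label{extremal}
If $\mu$ is ergodic, then $\tilde h_\Sigma(\mu,\xi)=\underline h_\Sigma(\mu,\xi)$.
\end{proposition}

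\begin{proof}
Take $\delta<1$ and $\cO,\cO'$ as in Lemma \ref{conc}. If $\Ex\tau_\lambda\in\cO'$, conditioning on the event $\tau_\lambda\in\cO$ gives
$$\Ent(\xi\circ\lambda)\leq\log2+\log\#\{\xi\circ\lambda':\tau_{\lambda'}\in\cO\}+\delta|V_n|\log|A|.$$
Hence $\tilde h_\Sigma\leq\underline h_\Sigma+\delta\log|A|$.
\end{proof}

\section{A preliminary result on linear recursions}

We need a linear system whose solutions can be decoded as in Lemma \ref{negl} (ii), and which nevertheless has many solutions on some approximation. The connection between such dimension counts and entropy is developed in \cite{GS}.

Our system is a Tanner code with Reed--Solomon local codes of rate less than $1/2$, a range in which counting equations gives nothing. Kopparty and Tamo \cite{KT} obtain positive rate in this range on graphs of growing degree; see \cite{DLZ,GTZ} for related constructions. We need fixed degree and large girth, and we give a complete proof. It uses Lang's covering, and the Cartier--Dwork operator in the manner of \cite{An}. It is modelled on the multiplicativity of mod $p$ Euler characteristics in $p$-covers \cite{Cr}, and on the supersingular curves of Hilbert modular surfaces \cite{BG}.

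Let $q=25$ and let $k$ be the field with $q$ elements. Consider the algebra generated over $k$ by $e,f$, in which $e^2$, $f^2$ and all words of length greater than $n$ are zero. It has a basis formed by $1$ and $2n$ alternating words. For a commutative $k$-algebra $S$, let $\cG(S)$ be the group of elements with coefficients in $S$ and constant term $1$. Raising coefficients to the power $q$ is an endomorphism $\Fr$ of $\cG(S)$. Put $e_s=1+se$ and $f_s=1+sf$, so that $e_se_{s'}=e_{s+s'}$ and $f_sf_{s'}=f_{s+s'}$.

Let $\Gamma=\alpha(k)*\beta(k)$ be the free product of two copies of the additive group of $k$. It acts on $T_n=k\times k\times\cG(k)$ by
$$(u,v,g)\alpha(s)=(u+s,v,ge_s),\qquad(u,v,g)\beta(s)=(u,v+s,gf_{s^5}).$$
A reduced word of length $j$, with $1\leq j\leq n$, multiplies $g$ by an element whose part of degree $j$ is nonzero. It therefore has no fixed point.

Let $C_n$ be the space of functions $P:T_n\to k$ such that, for every $t\in T_n$, the maps $s\mapsto P(t\alpha(s))$ and $s\mapsto P(t\beta(s))$ are polynomial of degree at most $10$.

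\begin{proposition}\label{code}
We have $\dim C_n\geq q^{2n}$.
\end{proposition}

\begin{proof}
Treat $u,v$ as indeterminates and put $\bar u=u^q-u$, $\bar v=v^q-v$. Let $\cR$ be obtained from $k[u,v]$ by adjoining the $2n$ coefficients of an element $g$ of $\cG$, subject to
\begin{equation}\label{lang}
\Fr(g)=g\,e_{\bar u}f_{\bar v^5}.
\end{equation}
Ordering the words by length presents $\cR$ as a tower of $2n$ extensions of the form $S'=S[z]/(z^q-z-c)$ with $c\in S$. So $\cR$ is free of rank $q^{2n}$ over $k[u,v]$, and $\cR/(\bar u,\bar v)$ is the algebra of functions on $T_n$. We will find a subspace of $\cR$ of dimension $q^{2n}$ which maps injectively into $C_n$.

\medskip
{\sl Step 1: the subspace.}
Define a $k$-linear operator $\psi$ on $k[u,v]$ by $\psi(u^{qi}v^{qj})=u^iv^j$, all other monomials being sent to $0$. It satisfies
\begin{equation}\label{semi}
\psi(P^qQ)=P\psi(Q).
\end{equation}
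An operator with this property extends from $S$ to $S'$. Indeed the elements $z^{qi}=(z+c)^i$, $0\leq i<q$, form an $S$-basis, and we set $\psi(\sum s_iz^{qi})=\sum\psi(s_i)z^i$. It suffices to check (\ref{semi}) for $P\in S$ and for $P=z$. The only case which is not immediate is
$$\psi(sz^{q^2})=\psi(sz^q+sc^q)=\psi(s)(z+c)=\psi(s)z^q .$$
The filtration of $S'$ by the degree in $z$ is stable under $\psi$, and its $q$ quotients are isomorphic to $(S,\psi)$.

Thus $(\cR,\psi)$ has a filtration with $q^{2n}$ quotients isomorphic to $(k[u,v],\psi)$. On $k[u,v]$, the operator $\psi$ fixes the constants and is locally nilpotent on the ideal $(u,v)$. Taking a primary component is exact on torsion $k[\psi]$-modules. Hence the generalized eigenspace $\cR_1\subset\cR$ for the eigenvalue $1$ has dimension $q^{2n}$. If $m$ is a large power of $5$, then $\psi^m=1$ on $\cR_1$.

\medskip
{\sl Step 2: expansions along orbits.}
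To each orbit of $\alpha(k)$ or $\beta(k)$ in $T_n$ we attach a homomorphism $\iota:\cR\to k[w][[\zeta]]$. For $c\in\cG(k[w][[\zeta]])$ with $c\equiv1\bmod\zeta$, the product
$$c_\infty=\lim_{j\to\infty}\Fr^j(c)\cdots\Fr(c)\,c$$
converges, and $\Fr(c_\infty)=c_\infty c^{-1}$. For the orbit $\{(s,v_0,\gamma e_s):s\in k\}$, define $\iota$ by
$$u=w,\quad v=v_0+\zeta,\quad g=\gamma c_\infty e_w,\qquad\text{where }c=e_{w^q}f_{-\bar v^5}e_{-w^q}.$$
For the orbit $\{(u_0,s,\gamma f_{s^5}):s\in k\}$, define it by
$$u=u_0+\zeta,\quad v=w,\quad g=\gamma c_\infty f_{w^5},\qquad\text{where }c=f_{w^5}e_{-\bar u}f_{-w^5}.$$
In the first case $\Fr(g)=\gamma c_\infty e_{w^q}f_{\bar v^5}$. In the second $\Fr(g)=\gamma c_\infty f_{w^5}e_{\bar u}f_{w^{5q}-w^5}$. So (\ref{lang}) holds in both. Setting $\zeta=0$ and $w=s$ gives evaluation at the points of the orbit.

The monomials $w^i\zeta^j$ occurring in $c-1$ satisfy $i\leq50$, $j\geq5$ in the first case, and $i\leq10$, $j\geq1$ in the second. Those of $c_\infty$ therefore satisfy $i\leq10j$. For a series $Q$ put
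$$\wt(Q)=\sup\{i-10(j+1):\ w^i\zeta^j\text{ occurs in }Q\}.$$
We have shown that $\wt(\iota P)<\infty$ for every $P\in\cR$.

\medskip
{\sl Step 3: the degree bound.}
Let $\mathcal C$ be the continuous $k$-linear operator on $k[w][[\zeta]]$ which sends $w^{qi+q-1}\zeta^{qj+q-1}$ to $w^i\zeta^j$ and kills the other monomials. Put $\psi'(Q)=\mathcal C(\iota(uv)^{q-1}Q)$. This operator satisfies (\ref{semi}). For $0\leq i,j<q$ it sends $\iota(u^iv^j)$ to $1$ if $i=j=0$, and to $0$ otherwise. By Step 1 the elements $P^qu^iv^j$ span $\cR$, so $\psi'\iota=\iota\psi$.

A monomial $w^i\zeta^j$ of $Q$ can contribute to a monomial $w^{i'}\zeta^{j'}$ of $\psi'(Q)$ only if $i=qi'$ and $j+1\leq q(j'+1)$. Hence $\wt(\psi'Q)\leq\wt(Q)/q$. For $P\in\cR_1$ we get $\wt(\iota P)\leq q^{-m}\wt(\iota P)$, so $\wt(\iota P)\leq0$. In other words,
\begin{equation}\label{deg}
\text{the coefficient of $\zeta^j$ in $\iota P$ has degree at most $10(j+1)$.}
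\end{equation}
The case $j=0$ shows that $P$ restricts to an element of $C_n$.

\medskip
{\sl Step 4: injectivity.}
The maps $\iota\bmod\zeta$, taken over all $\alpha(k)$-orbits, give a map $\cR/\bar v\cR\to\prod k[w]$ between free $k[u]$-modules of rank $q^{2n+1}$. Modulo $u$ it is the identification of $\cR/(u,\bar v)$ with the functions on $\{0\}\times k\times\cG(k)$. Its determinant is thus nonzero, and it is injective. The same holds for $\cR/\bar u\cR$ and the $\beta(k)$-orbits.

Suppose that a nonzero $P\in\cR_1$ vanishes on $T_n$. Since $10<q$, all the $\iota P$ vanish modulo $\zeta$. So $P$ is divisible by $\bar u$ and by $\bar v$. Let $i,j\geq1$ be maximal with $P\in\bar u^i\cR$ and $P\in\bar v^j\cR$. For some $\alpha(k)$-orbit, $\iota(P/\bar v^j)$ is nonzero modulo $\zeta$. As $\iota\bar v=\zeta^q-\zeta$, the coefficient of $\zeta^j$ in $\iota P$ is nonzero. It is divisible by $(w^q-w)^i$, so (\ref{deg}) gives $25i\leq10(j+1)$. In the same way $25j\leq10(i+1)$. Adding, we find $15(i+j)\leq20$, which is impossible.
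\end{proof}

Only the following consequence will be used.

\begin{corollary}\label{rec}
There are a free group $\Lambda$ of finite rank, an approximation $(V_n)$ of $\Lambda$, a homomorphism $\varphi:\Lambda\to\Z$, a finite set $\Phi\subset\Lambda$ on which $\varphi\geq1$, a finite-dimensional $k$-vector space $E$, and linear maps $L_g:E\to E$, $g\in\Phi$, with the following property. The functions $x:V_n\to E$ satisfying
\begin{equation}\label{recursion}
x(v)=\sum_{g\in\Phi}L_g\,x(vg)\qquad\text{for all }v
\end{equation}
form a space of dimension at least $|V_n|$.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the kernel of the action of $\Gamma$ on $k\times k$. It has finite index and meets no conjugate of a free factor nontrivially, so it is free of finite rank. Take $V_n=\{(0,0)\}\times\cG(k)$, which has $q^{2n}$ points. Write $\Gamma=\bigsqcup_{\rho\in\mathcal T}\Lambda\rho$ and $E=k^{\mathcal T}$. To $P\in C_n$ we associate, injectively, the function $x(v)=(P(v\rho))_{\rho\in\mathcal T}$.

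Choose $S\subset k\times k$ with exactly $11$ points in each row and each column. Let $\Gamma$ act on $k\times k\times\Z$ as follows. When $\alpha(s)$ moves a point of $k\times k$, it adds the increment of $1_S$ to the last coordinate. When $\beta(s)$ does, it subtracts that increment. Let $\varphi(\gamma)$ be the last coordinate of $(0,0,0)\gamma$. Then $\varphi(g\gamma)=\varphi(g)+\varphi(\gamma)$ for $g\in\Lambda$ and $\gamma\in\Gamma$.

For every $\gamma$, one of the cosets $\gamma\alpha(k)$, $\gamma\beta(k)$ contains at least $11$ elements $\gamma'$ with $\varphi(\gamma')=\varphi(\gamma)+1$. It is the first if $(0,0)\gamma\notin S$, and the second otherwise. By interpolation, $P(v\gamma)$ is a linear combination of these $P(v\gamma')$, with coefficients independent of $n$, $v$ and $P$. Start from $\rho\in\mathcal T$ and repeat this more than $\max_{\mathcal T}\varphi-\min_{\mathcal T}\varphi$ times. This expresses $P(v\rho)$ through values $P(vg\rho')$ with $g\in\Lambda$, $\rho'\in\mathcal T$ and $\varphi(g)\geq1$, which is (\ref{recursion}).
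\end{proof}

\section{An action whose square has zero entropy}

\subsection{Motivation}
By Corollary \ref{rec}, solutions of (\ref{recursion}) can carry positive entropy. By Lemma \ref{negl} (ii), they carry none in the presence of a height function which increases along $\Phi$. We let a small proportion $\eta$ of the $\Lambda$-orbits carry many solutions, and put a height function on the others. For the concavified entropy such a mixture retains an amount of order $\eta$. In the square, the heights of either copy decode both copies, so only a proportion $\eta^2$ of the orbits is left. We recover those from parity checks between different orbits, which cost less entropy than we have.

This is done in 7.2 for a free group $H$ of large rank. In 7.3 we embed $H$ in a given free group, in such a way that the new $H$-orbits all carry heights. That step also produces freeness and weak mixing.

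\subsection{A measure for a free group of large rank}
We keep the notation of Corollary \ref{rec}, and put
$$N=2\dim E+1,\qquad\eta=1/N,\qquad\ell=N^2 .$$
Let $H=\Lambda*\langle s_1,s_2\rangle$, where $\langle s_1,s_2\rangle$ is free of rank two, and extend $\varphi$ by $\varphi(s_1)=\varphi(s_2)=0$. Let $I$ be either $\{1\}$ or $\N=\{1,2,\ldots\}$, and put
$$K=(\Z_2\sqcup\{*\})\times(E^I)^\ell,$$
with the convention $*+j=*$. A labelling by $K$ is written $(p,x)$, with $x=(x_1,\ldots,x_\ell)$. For $m\in I$, let $\xi_m:K\to(E^m)^\ell$ retain the first $m$ coordinates of each $x_i$.

\begin{lemma}\label{nu}
There are an approximation $(U_n)$ of $H$ and random labellings $\lambda_n:U_n\to K$ with $\Ent(\xi_m\circ\lambda_n)\geq m|U_n|\log q$ for all $m\in I$, whose barycenters converge to a measure $\nu$ on $K^H$ with the following properties.
\begin{enumerate}
\item[(a)] Almost surely $p(hg)=p(h)+\varphi(g)$ for $h\in H$ and $g\in\Lambda$.
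\item[(b)] The events $\{p(h)=*\}$, $h\in\langle s_1,s_2\rangle$, are independent, of probability $\eta$.
\item[(c)] Almost surely each $x_i$ satisfies (\ref{recursion}) on $H$, coordinatewise.
\item[(d)] Almost surely $\sum_{i=1}^\ell x_i(hs^i)=0$ for $h\in H$ and $s\in\{s_1,s_2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_n=V_n\times\Z/2^n\Z\times\{1,\ldots,N\}$, viewed as $N$ sheets. The group $\Lambda$ acts on the first coordinate. On the sheets $2,\ldots,N$ it also translates the second coordinate by $\varphi$. Put $p=*$ on the first sheet. Elsewhere let $p$ be the representative in $[0,2^n)$ of the second coordinate.

Let $U_n$ be the disjoint union of copies of $W_n$ indexed by the pairs of permutations of $W_n$, with $s_1,s_2$ acting on each copy by the corresponding pair. Start at a uniform point of $U_n$ and explore a fixed finite subtree of the Cayley tree of $H$. Each new $s_1$- or $s_2$-edge leads to a point of $W_n$ whose conditional law is within $o(1)$ of uniform. With probability tending to one, no point is met twice. So $(U_n)$ is an approximation, and the values of $p$ on distinct cosets of $\Lambda$ are asymptotically independent. This gives (b) in any limit. The identity in (a) holds modulo $2^n$ on $U_n$, and hence exactly in the limit.

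The first sheets form a union of copies of $V_n$, with $\eta|U_n|$ points. The functions $U_n\to E^\ell$ satisfying the equations in (c) therefore form a space of dimension at least $\ell\eta|U_n|=N|U_n|$. The equations in (d) impose $2|U_n|\dim E$ linear conditions, and leave a space of dimension at least $|U_n|$. Choose the coordinates of $x$ indexed by $I$ independently and uniformly in this space. Finally pass to a subsequence along which the barycenters converge.
\end{proof}

We do not need to know whether $\nu$ is ergodic.

\subsection{Arbitrary nonabelian free groups}
Let $F$ be free on a finite basis containing two letters $a,b$. Define $\theta:F\to\Z$ by $\theta(a)=1$, $\theta(b)=-1$, and $\theta=0$ on the other basis elements. Let $h_1,\ldots,h_r$ be a basis of $H$.

Given positive words $u_1,\ldots,u_r$ of length $L$ in $a,b$, form a labelled graph $Y$ as follows. Take a directed path of $a$-edges with vertices $o=o_1,\ldots,o_r$, and attach at $o_j$ a loop labelled $bab\,u_j\,b$. No vertex has two incoming, or two outgoing, edges with the same label. Hence \cite{St} the map
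$$h_j\mapsto a^{j-1}\,bab\,u_j\,b\,a^{1-j}$$
embeds $H$ in $F$, and the reduced word of any element of $H$ labels a closed path at $o$. We identify $H$ with its image. The words are chosen by the usual small cancellation argument.

\begin{lemma}\label{words}
One can choose $L$, the words $u_j$ and an integer $L_1$ so that $\theta(g)>L_1$ for all $g\in\Phi$, and so that two reduced paths of length $L_1$ in $Y$ with the same label are equal.
\end{lemma}

\begin{proof}
Fix $\kappa>0$ with $\kappa|\varphi(h_j)|\leq1/2$ for all $j$. Choose all letters independently, those of $u_j$ being $a$ with probability $(1+\kappa\varphi(h_j))/2$. Let $L$ be a large square and $L_1=4\sqrt L$. By the law of large numbers, $\theta(h_j)/L\to\kappa\varphi(h_j)$ in probability. So with probability tending to one, $\theta(g)\geq\kappa L/2>L_1$ for $g\in\Phi$.

The probability that some word of length $\sqrt L$ occurs at two different positions in $u_1,\ldots,u_r$ is at most $(rL)^2(3/4)^{\sqrt L}$. We may assume that this does not happen. A reduced path of length $L_1$ runs inside the segments labelled $u_j$, except during one interval of at most $r+5$ steps. For two such paths there are thus $\sqrt L$ consecutive steps during which each stays inside one segment. If the labels are equal, the paths have the same direction there, because the $u_j$ are positive. They therefore coincide during these steps. They then coincide everywhere, since a path in $Y$ is determined by its label and its position at one time.
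\end{proof}

Let $R$ be the largest length in $F$ of an element of $\Phi$. The Schreier graph of $H$ in $F$ consists of $Y$ with trees attached. Let $Y^+$ be the $R$-neighbourhood of $Y$ in this graph, together with one isolated vertex $\infty$, and let $\cY$ be its vertex set. For each basis element $s$ of $F$, the $s$-edges define a partial bijection $y\mapsto ys$ of $\cY$. Put
$$c(y,s)=\begin{cases}0&\text{if an $s$-edge of $Y$ starts at $y$,}\\ \theta(s)&\text{otherwise.}\end{cases}$$
Put $\nu_y=\nu$ for $y\neq\infty$, and let $\nu_\infty$ be a fixed Dirac mass on $K^H$.

\begin{definition}
Let $\Omega=\cY\times K^H\times\Z_2$. Choose $(y,z,t)\in\Omega$ with $y$ uniform, $z$ of conditional law $\nu_y$, and $t$ independent with Haar distribution. The transition $(y,z,t)\to(y',z',t')$ along a basis element $s$ is the following.
\begin{itemize}
\item If $ys$ is defined, then $y'=ys$. We put $z'=zh_j$ if this edge is the last edge of the $j$-th loop, and $z'=z$ otherwise.
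\item If $ys$ is not defined, then $y'$ is uniform outside the range of $s$, and $z'$ is drawn afresh with law $\nu_{y'}$. We call this a \emph{jump}.
\item In both cases $t'=t+c(y,s)$.
\end{itemize}
These transitions preserve the initial law, since $\nu$ is $H$-invariant. Along $s^{-1}$ we use the reversed transition. Let $\mu$ be the law of the resulting stationary Markov chain on the Cayley tree of $F$, and let $X=(\Omega^F,\mu)$.
\end{definition}

We write $\omega(1)=(y(\omega),z(\omega),t(\omega))$. Transitions along edges of $Y^+$ are deterministic in both directions. So the set $D=\{y=o\}$ is $H$-invariant. The map $z:D\to K^H$ is $H$-equivariant, and has law $\nu$ conditionally on $D$.

\begin{lemma}\label{height}
For $\omega\notin D$ and $g\in\Phi$ we have $t(\omega g)-t(\omega)\in\{1,\ldots,R\}$.
\end{lemma}

\begin{proof}
Follow the states of $\omega$ along the reduced word of $g$. Call a step internal if it follows an edge of $Y$. An internal step does not change $t$, and any other step changes $t$ by the value of $\theta$ on its letter. The total is thus an integer not exceeding $R$.

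A reduced path which leaves $Y$ moves outwards in an attached tree for the next $R$ steps. So the internal steps form an interval. If there were at least $L_1$ of them, then by Lemma \ref{words} they would agree with the corresponding steps of the closed path at $o$ labelled $g$. Going backwards along that path would give $y(\omega)=o$. Hence there are fewer than $L_1$ internal steps, and the total is at least $\theta(g)-L_1\geq1$.
\end{proof}

\begin{lemma}\label{models}
There is an approximation $\Sigma$ of $F$ such that
$$\tilde h_\Sigma(\mu,\hat\xi_m)\geq\frac{m\log q}{|\cY|}\qquad(m\in I),$$
where $\hat\xi_m(y,z,t)=\xi_m(z(1))$.
\end{lemma}

\begin{proof}
Each basis element $s$ acts partially on $U_n\times\{1,\ldots,n\}\times\cY$. It sends $(u,i,y)$ to $(uh_j,i,ys)$ along the last edge of the $j$-th loop, and to $(u,i,ys)$ along the other edges. Let $\mathcal E_n$ be the set of all ways of extending these partial bijections to permutations. Put
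$$V'_n=\mathcal E_n\times U_n\times\{1,\ldots,n\}\times\cY\times\Z/2^n\Z .$$
On a point $(\sigma,u,i,y,t)$, let $s$ act by applying its extension in $\sigma$ to $(u,i,y)$ and adding $c(y,s)$ to $t$.

Since $c$ vanishes on $Y$ and the rest of $Y^+$ consists of trees, there is a function $\gamma:\cY\to\Z$ with $c(y,s)=\gamma(ys)-\gamma(y)$ whenever $ys$ is defined. For each triple $(\sigma,i,j)$ with $j\in\Z/2^n\Z$, take an independent copy $\lambda^{\sigma,i,j}$ of $\lambda_n$. Label the point $(\sigma,u,i,y,t)$ by $(y,z,t)$, where $t$ is represented in $[0,2^n)$ and
$$z=\big(\lambda^{\sigma,i,t-\gamma(y)}\big)_u\in K^H\qquad\text{if }y\neq\infty .$$
If $y=\infty$, let $z$ be the atom of $\nu_\infty$. The composition of this random labelling with $\hat\xi_m$ determines all the $\xi_m\circ\lambda^{\sigma,i,j}$. Its entropy is thus at least $m|V'_n|\log q/|\cY|$.

It remains to identify the limit of the barycenters. Start at a uniform point of $V'_n$ and explore a fixed finite subtree of $F$, revealing $\sigma$ as needed. Along an edge of $Y^+$, both $i$ and $t-\gamma(y)$ stay constant, so $(y,z)$ makes the prescribed transition. Along any other edge not yet revealed, we arrive at a point whose conditional law is within $o(1)$ of uniform among the allowed triples $(u,i,y)$. With probability tending to one its index $i$ is new. Its labelling is then independent of those already seen, so for $y\neq\infty$ the conditional law of $z$ is within $o(1)$ of $\Ex\tau_{\lambda_n}$, which tends to $\nu$.

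Two vertices of the subtree joined by edges of $Y^+$ reach the same point only if $u$ is fixed by one of finitely many nontrivial elements of $H$. This has probability $o(1)$. So with probability tending to one all explored points are distinct, and $\Sigma=(V'_n)$ is an approximation. Finally $t$ is initially uniform, and has the prescribed increments modulo $2^n$. The barycenters therefore converge to $\mu$.
\end{proof}

\subsection{The entropy of $X$ and of its square}

\begin{theorem}\label{main}
Let $F$ be a nonabelian free group of finite rank. The action of $F$ on $X$ has the following properties.

\medskip
{\sl $(1)$ (Weak mixing)}
The element $a$ acts by a mixing transformation. In particular $X$ and $X\times X$ are weakly mixing.

\medskip
{\sl $(2)$ (Freeness)}
The action is essentially free.

\medskip
{\sl $(3)$ (Positive entropy)}
If $I=\N$ then $h(X)=\infty$, and if $I=\{1\}$ then $0<h(X)<\infty$. The same holds for the sofic entropy of $X$ with respect to $\Sigma$.

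\medskip
{\sl $(4)$ (Vanishing for the square)}
In both cases
$$h(X\times X)=0 .$$
\end{theorem}

\begin{corollary}
Rokhlin entropy is not additive under direct products of free weakly mixing actions of $F$, and one can have $\Pi(X\times X)\neq\Pi(X)\otimes\Pi(X)$. There is such an action which has no generating partition of finite entropy, and whose square has a generating partition into two sets.
\end{corollary}

\begin{proof}[Proof of corollary]
By (3) the algebra $\Pi(X)$ is proper, while by (4) the algebra $\Pi(X\times X)$ is everything. For the last assertion take $I=\N$ and apply Seward's theorem \cite{S1}: an ergodic action on a nonatomic space with Rokhlin entropy less than $\log 2$ has a generating partition into two sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\sl $(1)$} Every cycle of $Y^+$ contains a $b$-edge. The $a$-edges thus divide $\cY$ into directed paths, possibly reduced to a vertex, which we call strings. Along the axis $\langle a\rangle$, the process $y$ runs through a string and then jumps to the beginning of a uniformly chosen string. A string with $n$ vertices and $n'$ edges in $Y$ takes time $n$ and adds $n-n'$ to $t$.

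Fix $M=2^j$ and consider the finite chain $(y,t\bmod M)$. The string $\{\infty\}$ takes time $1$ and adds $1$. So the chain is irreducible and its period divides $M$. The string containing the middle edge of an initial word $bab$ has $n'=1$. Running once through it, and a suitable number of times through $\{\infty\}$, gives a return time congruent to $1$ modulo $M$. The chain is therefore aperiodic, hence mixing. Passing to the inverse limit, the process $(y,t)$ on the axis is mixing.

The coordinate $z$ is constant along a string and is drawn afresh at each jump. Given the states on the axis, the parts of the tree hanging from its vertices are independent, and the law of each depends only on the state at its root. As a $\langle a\rangle$-action, $X$ is thus a factor of the product of a mixing process and a Bernoulli shift, and is mixing.

\medskip
{\sl $(2)$} Let $g\neq1$. Choose $f\in\{1,b\}$ with $g\notin f\langle a\rangle f^{-1}$. The lines $f\langle a\rangle$ and $gf\langle a\rangle$ are disjoint. For large $n_0$, the sequences $(\omega(fa^n))_{n\geq n_0}$ and $(\omega(gfa^n))_{n\geq n_0}$ are therefore independent given their first terms. Each makes infinitely many jumps, with a uniform choice among at least two strings each time. So they are almost surely different, and $\omega g\neq\omega$.

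\medskip
{\sl $(3)$} The measure $\mu$ is ergodic by (1). Propositions \ref{bound} and \ref{extremal} and Lemma \ref{models} give
$$h(X)\geq\tilde h_\Sigma(\mu,\hat\xi_m)=\underline h_\Sigma(\mu,\hat\xi_m)\geq\frac{m\log q}{|\cY|}\qquad(m\in I).$$
This proves the lower bounds.

For $\omega\in D$ write $z(\omega)(1)=(p(\omega),x(\omega))$. For $\omega\notin D$ put $p(\omega)=*$ and $x(\omega)=0$. The translates of $1_D,t,p,x$ generate the $\sigma$-algebra of $X$. Indeed, let $y_0\neq\infty$ and let $g$ label a path from $o$ to $y_0$ which avoids the last edges of the loops. Then $y(\omega)=y_0$ if and only if $\omega g^{-1}\in D$. In that case $z(\omega)=z(\omega g^{-1})$, and this is the family of values of $(p,x)$ at the points $\omega g^{-1}h$, $h\in H$.

By (2), every nontrivial element of $F$ acts aperiodically, so Lemma \ref{negl} (i) applies. The function $1_D$ is $H$-invariant, hence negligible, and then so is $y$. The relations
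$$t(\omega a)=t(\omega)+c(y(\omega),a),\qquad p(\omega g)=p(\omega)+\varphi(g)\quad(g\in\Lambda)$$
show that $t$ and $p$ are negligible modulo each power of $2$. Therefore
\begin{equation}\label{base}
1_D,\ t\text{ and }p\text{ are $\Pi(X)$-measurable.}
\end{equation}
If $I=\{1\}$, then (\ref{pinsker}) gives $h(X)\leq\ell\log|E|$. The same bound holds for sofic entropy, since the proof of Proposition \ref{bound} also works with $\limsup$.

\medskip
{\sl $(4)$} Write $(\omega,\omega')$ for a point of $X\times X$ and put $\Pi=\Pi(X\times X)$. By (\ref{base}), the functions $1_D,t,p$ of both copies are $\Pi$-measurable. By symmetry it is enough to show that $x(\omega)$ is $\Pi$-measurable. We treat the coordinates indexed by $I$ one at a time, so we may regard $x$ as taking values in the finite set $E^\ell$.

Consider the set
$$Z=\{\omega\in D,\ \omega'\in D,\ p(\omega)=p(\omega')=*\}\in\Pi .$$
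We first recover $x(\omega)$ outside $Z$. On $\{\omega\notin D\}$ it is zero. Everywhere it satisfies $x_i(\omega)=\sum_{g\in\Phi}L_gx_i(\omega g)$, by Lemma \ref{nu} (c). Apply Lemma \ref{negl} (ii) to the three $\Lambda$-invariant sets
$$\{\omega'\notin D\},\qquad\{p(\omega)\neq*\},\qquad\{p(\omega')\neq*\},$$
with the respective heights $t(\omega')$, $p(\omega)$ and $p(\omega')$. The increments along $\Phi$ are bounded positive integers, by Lemma \ref{height} for the first and by Lemma \ref{nu} (a) for the other two. So the restriction of $x(\omega)$ to the complement of $Z$ is $\Pi$-measurable.

Now condition on $D\times D$. Call a pair $(h,i)\in\langle s_1,s_2\rangle\times\{1,\ldots,\ell\}$ \emph{erased} if $(\omega h,\omega'h)\in Z$. The unknown $x_i(\omega h)$ occurs in exactly two of the equations of Lemma \ref{nu} (d), one for $s_1$ and one for $s_2$. View the equations as vertices and the unknowns as edges. This gives an $\ell$-regular graph. Along a path without backtracking, $h$ is multiplied alternately by nonzero powers of $s_1$ and $s_2$. Hence each component is a tree, and distinct edges of a component have distinct values of $h$.

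By Lemma \ref{nu} (b) and the independence of the two copies, the erased edges of a component form a Bernoulli percolation with parameter
$$\eta^2=\frac1\ell<\frac1{\ell-1}.$$
Its clusters are almost surely finite. A finite cluster with at least one edge has a leaf. The equation at that leaf contains exactly one erased unknown, and so determines it. Removing leaves repeatedly, we express each erased unknown as a finite linear combination of unknowns which are not erased. The combination depends only on the erasure pattern, which is $\Pi$-measurable. So $x(\omega)$ is $\Pi$-measurable on $Z$ as well, and $h(X\times X)=0$.
\end{proof}

\section{Variants}

A single height function defined on the whole space is enough to decode $X$. Let $O$ be the odometer action of $F$ on $\Z_2$, in which $g$ adds $\theta(g)$. Let $F_M=\theta^{-1}(M\Z)$, a normal subgroup of index $M$. For amenable groups, restriction to a subgroup of index $M$ multiplies entropy by $M$. The second statement below shows that this fails for Rokhlin entropy, even when the subgroup acts ergodically.

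\begin{proposition}
\begin{enumerate}
\item (Product with an odometer) The action $X\times O$ is free and ergodic, and $h(O)=h(X\times O)=0$.
\item (Subgroups of finite index) Let $I=\{1\}$. Every $F_M$ acts ergodically on $X$, and the Rokhlin entropy of this action lies between $h(X)>0$ and $R\ell\log|E|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Freeness and ergodicity follow from Theorem \ref{main} (1) and (2). By Lemma \ref{words} we have $1\leq\theta(g)\leq R$ for $g\in\Phi$.

\medskip
{\sl $(1)$} The coordinate of $O$ is negligible modulo each power of $2$, by Lemma \ref{negl} (i) with $g=a$. Use it as the height in Lemma \ref{negl} (ii), with $J=X\times O$. Then every coordinate of $x$ is negligible, and we conclude by (\ref{base}).

\medskip
{\sl $(2)$} A partition which generates under $F_M$ generates under $F$, whence the lower bound. Every element of $F$ can be written $fa^i$ with $f\in F_M$ and $0\leq i<M$. So the $F_M$-translates of the function $(x(\omega a^i))_{0\leq i<R}$ determine $x(\omega g)$ whenever $\theta(g)\bmod M\in[0,R)$. By the induction of Lemma \ref{negl} (ii) they determine all the $x(\omega g)$. A function which is negligible for $F$ is negligible for $F_M$, since one can replace a partition by the join of $M$ translates. The upper bound now follows from (\ref{base}) and (\ref{pinsker}).
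\end{proof}

\begin{remark}
The action of $F$ on $X$ is not mixing, since $D$ is $H$-invariant. Our argument does not decide (\ref{add}) for mixing actions, nor when one of the two actions is a Bernoulli shift.
\end{remark}

\end{document}
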